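\documentclass[12pt]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Hd}{\mathcal{H}_d}
\newcommand{\ff}{\mathbf{f}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\wh}{\widehat}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\inte}{int}

\begin{document}

\title{On the structural stability of holomorphic endomorphisms of the projective plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $\P^2(\C)$ admits structurally stable holomorphic endomorphisms of every degree $d\geq 2$: every nearby endomorphism is conjugate to the given one by a homeomorphism of the whole plane. Each hyperbolic component of the space of rational maps of degree $d$ produces such maps, and they form infinitely many conjugacy classes. The conjugacy is obtained by integrating an invariant, non-Lipschitz vector field which is compatible with the crossings and folds of a Cantor set of unstable manifolds.
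\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a holomorphic endomorphism of $\P^k:=\P^k(\C)$ of algebraic degree $d\geq2$. The best understood part of its dynamics takes place on the \emph{Julia set} $J$, the support of its measure of maximal entropy, see \cite{DS10}. By theorems of de Th\'elin and Dinh \cite{dTh06,Dinh07}, this set carries all ergodic measures of entropy larger than $(k-1)\log d$. Bazarbaev, Bianchi, and Rakhimov \cite{BBR24} proved a version of this fact for polynomial-like maps. Using \cite{BR24}, they deduced that measures of large entropy can be followed in any family which is stable in the sense of \cite{BBD18,B19}.

This theory of stability concerns only the Julia set. When $k\geq2$, a large part of the dynamics lies outside $J$: there can be attracting sets, and saddle sets of entropy $(k-1)\log d$. The classical notion which controls all orbits at once is the following one. The map $f$ is \emph{structurally stable} if, for every endomorphism $g$ close enough to $f$, there is a homeomorphism $h$ of $\P^k$ with $h\circ f=g\circ h$.

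\medskip

For $k=1$, structurally stable maps are dense \cite{MSS83,McS98}. For $k\geq2$, even stability on the Julia set is not dense \cite{Du17,Ta21}, and the first question is whether structurally stable endomorphisms exist at all. To our knowledge, no example was known in any dimension $k\geq 2$. The closest results are the following. Hyperbolic endomorphisms of $\P^2$ were studied by Forn{\ae}ss and Sibony \cite{FS98}, and Jonsson \cite{Jo98} showed that hyperbolic sets move holomorphically at the level of backward orbits. Berger and Kocsard \cite{BK17} proved a structural stability theorem for inverse limits. Berger \cite{Be12} obtained true conjugacies for smooth maps with singularities, when the non-wandering set is the union of an attractor and a repeller. Buzzard and Jenkins \cite{BJ08} treated hyperbolic polynomial automorphisms of $\C^2$, which have no critical points.

The difficulty is to deal with saddle sets and critical points together. A conjugacy has to preserve all the forward images of the critical curve. These accumulate on a Cantor set of unstable manifolds, which cross each other and are folded by the map. All these incidences must persist.

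\medskip

Denote by $\Hd$ the space of endomorphisms $F=[P:Q:R]$ of $\P^2$ of degree $d$. Let $\mathcal W_d\subset\Hd$ be the open set of maps for which
\[
p_F:=[P(x_0,x_1,0):Q(x_0,x_1,0)]
\]
is a hyperbolic rational map of degree $d$. Our main result is as follows.

\begin{theorem}\label{t:main}
For every $d\geq2$, there exist structurally stable endomorphisms of $\P^2$ of degree $d$. More precisely, for every $[P:Q:R]$ in an open and dense subset of $\mathcal W_d$, and every sufficiently small $\eta\in\C^*$, the map
\[
f=[P:Q:\eta R]
\]
is structurally stable. The conjugacy between $f$ and a nearby map $g$ can be chosen to depend continuously on $g$ and to be the identity for $g=f$.
\end{theorem}

The open dense set is explicit, see Definition \ref{d:adm}. Maps of this form have an attracting set near a line, and have long been a source of examples \cite{FW99,FS01,Dinh07}. They have an invariant measure of entropy $\log d$ outside $J$, so the conjugacy also moves measures to which the results on large entropy do not apply.

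\begin{corollary}\label{c:infinite}
For every $d\geq2$, the structurally stable maps in $\Hd$ form infinitely many topological conjugacy classes.
\end{corollary}

The proof of Theorem \ref{t:main} is given in Section \ref{s:proof}. As in the isotopy lemmas of Thom and Mather, we integrate an invariant vector field on the product of the parameter space with the phase space. In the spirit of Palis--Smale \cite{PS70} and Robbin \cite{Ro71}, we first extend the unstable directions to an invariant hyperplane field. This field turns out to be log-Lipschitz, which is just enough for the uniqueness of integral curves. At a crossing, we require the vector field to be tangent to two such hyperplane fields. At a fold, we use one hyperplane field and its mirror image. Section \ref{s:prelim} contains the genericity statements, and Section \ref{s:further} the proof of Corollary \ref{c:infinite}. We do not settle the case $k\geq3$.

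\section{Preliminaries}\label{s:prelim}

\subsection{Flows and lifts}
We identify a real tangent vector to a complex manifold with its $(1,0)$-part. Set $\ell(r):=r\log(1/r)$. A function, form, or vector field is \emph{log-Lipschitz} if it has locally a modulus of continuity $O(\ell)$. This class is stable under sums, products, and composition with smooth maps.

We say that a continuous vector field is \emph{integrable} if there is only one integral curve through each point. Log-Lipschitz fields are integrable, by Osgood's criterion. An integrable field generates a continuous local flow, see \cite{Ha82}. This flow preserves every closed submanifold to which the field is tangent, as one sees by applying Peano's theorem on the submanifold.

\begin{lemma}\label{l:lift}
Let $(f_\lambda)$ be a holomorphic family in $\Hd$, parametrized by a ball centred at $0$, and let $\Delta_\lambda$ be the set of critical values of $f_\lambda$. Let $\Omega$ be an open set containing $\Delta_0\cup f_0(\Omega)$. Let $h_\lambda:\Omega\to\P^2$ be a continuous family of open embeddings such that
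\[
h_0=\mathrm{id},\qquad h_\lambda(\Delta_0)=\Delta_\lambda,\qquad f_\lambda\circ h_\lambda=h_\lambda\circ f_0 .
\]
Then $h_\lambda$ extends to a continuous family of homeomorphisms $f_0^{-1}(\Omega)\to f_\lambda^{-1}(h_\lambda(\Omega))$ with the same three properties.
\end{lemma}

\begin{proof}
The map $(\lambda,u)\mapsto(\lambda,f_\lambda(u))$ is a covering over the complement of the critical values. Lifting homotopies, we get a continuous family of homeomorphisms
\[
\tilde h_\lambda:f_0^{-1}(\Omega\setminus\Delta_0)\to f_\lambda^{-1}(h_\lambda(\Omega)\setminus\Delta_\lambda)
\]
with $\tilde h_0=\mathrm{id}$ and $f_\lambda\circ\tilde h_\lambda=h_\lambda\circ f_0$. By uniqueness of lifts, it agrees with $h_\lambda$ where both are defined.

Take $u\in f_0^{-1}(\Delta_0)$. A complex curve does not disconnect a ball. Hence the cluster set of $\tilde h_{\lambda'}(u')$ as $(\lambda',u')\to(\lambda,u)$ is connected. It lies in the finite set $f_\lambda^{-1}(h_\lambda(f_0(u)))$, so it is a point. Thus $\tilde h_\lambda$ extends continuously. The same argument applies to its inverse.
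\end{proof}

\subsection{Admissible maps}
Set $L:=\{x_2=0\}$ and $o:=[0:0:1]$, and let $\pi:\P^2\setminus\{o\}\to L$ be the projection from $o$. A point $u$ lies \emph{over} a subset of $L$ if $\pi(u)$ belongs to that subset. The group $\mathrm{GL}_2(\C)$ acts on $\P^2$ through the coordinates $(x_0,x_1)$. For $F\in\Hd$, let $C$ be its critical divisor and set
\[
\Delta:=F(C),\qquad\Gamma:=F(L).
\]
When $o\notin\Gamma$, we have $p_F=\pi\circ F|_L$.

\begin{lemma}\label{l:generic}
There is a non-empty Zariski open set $\mathcal G\subset\Hd$, invariant under composition on either side with $\mathrm{GL}_2(\C)$, such that every $F\in\mathcal G$ has the following properties.
\begin{enumerate}
\item[(G1)] The divisor $C$ is smooth, and $F:C\to\Delta$ is birational. Near every point of $\P^2$, the family of curves $\Delta_{F'}$, for $F'$ close to $F$, becomes constant in suitable coordinates depending holomorphically on $F'$.
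\item[(G2)] The map $F:L\to\Gamma$ is a birational immersion, and $\Gamma$ has only ordinary double points.
\item[(G3)] Every $y\in\Gamma\cap\Delta$ is a smooth point of both curves. Let $x$ be its preimage in $L$. If $x\notin C$, then $\Gamma$ is transverse to $\Delta$ at $y$. If $x\in C$, then $L$ is transverse to $C$ at $x$.
\item[(G4)] We have $o\notin\Gamma\cup\Delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \cite[Theorem 1.1]{CF11}, a general projection of a smooth projective surface to $\P^2$ has a smooth ramification curve, which maps birationally onto a branch curve with only nodes and ordinary cusps. We apply this to the $d$-th Veronese surface. On a smaller Zariski open set, the numbers of nodes and of cusps are constant. In the versal deformations $st=a$ and $t^2=s^3+as+b$, the total Milnor number drops in every fibre except the central one. Hence the family of branch curves is locally trivial there. This gives (G1).

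Property (G2) is the classical description of a general plane projection of a rational normal curve.

For (G3), fix $F$ satisfying (G1). A general line is transverse to the reduced curve $F^{-1}(\Delta)$ and avoids the finite set $F^{-1}(\mathrm{Sing}\,\Delta)$. It does not contain two distinct points with the same image in $\Delta$, because such pairs form a family of dimension one. So (G3) holds after precomposing $F$ with a general automorphism. Similarly, (G4) holds after postcomposing with a general automorphism. These conditions are constructible and dense, so they hold on a Zariski open set. As (G1)--(G4) are invariant under $\mathrm{GL}_2(\C)$, we can replace this set by the union of its translates.
\end{proof}

For $F\in\mathcal G$, the curve $\Gamma\cup\Delta$ has degree $n_d:=d+3d(d-1)$. Let $E=E_F\subset L$ be the finite set of points $e$ such that the line through $o$ and $e$ meets $\Gamma\cup\Delta$ in fewer than $n_d$ points. It is the projection of the singular points of $\Gamma\cup\Delta$ and of the points where this curve is tangent to a fibre of $\pi$. In particular, it contains the critical values of $p_F$. Being the zero set of a discriminant, it depends continuously on $F$.

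\begin{definition}\label{d:adm}
A map $F\in\mathcal G$ is \emph{admissible} if the orbit under $p_F$ of every point of $E$ converges to an attracting cycle, and $p_F^n(E)\cap E=\emptyset$ for every $n\geq1$.
\end{definition}

\begin{lemma}\label{l:dense}
Admissible maps form a non-empty open and dense subset of $\mathcal W_d$.
\end{lemma}

\begin{proof}
An admissible map belongs to $\mathcal W_d$, since all critical values of $p_F$ are attracted by attracting cycles. No periodic point lies in $E$, so $p_F^n(E)$ is far from $E$ for large $n$. It follows that admissibility is an open condition.

Take $F\in\mathcal G$ and $B\in\mathrm{GL}_2(\C)$. Replacing $F$ by $F\circ B$ does not change $E$, and replaces $p_F$ by $p_F\circ B$. Choose $q,q'\in L$ with $q'\notin E$ and $p_F(q)\notin E\cup\{q'\}$. Let $B$ tend to the constant $q$ on $L\setminus\{q'\}$. Then $p_F\circ B$ sends $E$ into a small disc around $p_F(q)$, and maps this disc compactly into itself. So $F\circ B$ is admissible. In particular, each condition $p_F^n(E)\cap E\neq\emptyset$ defines a proper algebraic subset of $\mathcal G$. By Baire's theorem, it remains to show that the maps for which $E$ avoids the Julia set $J(p_F)$ are dense in $\mathcal W_d\cap\mathcal G$.

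Fix a map in $\mathcal W_d\cap\mathcal G$, and consider the affine space $\mathcal A$ of triples $(P,Q,R)$ with the same restrictions $P|_L$ and $Q|_L$. All of them induce the same hyperbolic map $p$. We claim that, for each $e\in J(p)$, the general element of $\mathcal A$ satisfies $e\notin E$. The condition that the line through $o$ and $e$ meets the cycle $F_*[L]+F_*[C]$ in exactly $n_d$ distinct points is Zariski open in $F$. So it is enough to find one endomorphism in $\mathcal A$ satisfying it.

We can assume that $e=[0:1:0]$. As $e$ is not a critical value of $p$, the form $P|_L$ has simple zeros. By Bertini's theorem, we can choose $P$ so that the curve $D:=\{P=0\}$ is smooth, and then $Q$ so that it cuts a reduced divisor on $D$. This divisor avoids $D\cap L$. The line $\{x_0=0\}$ meets $\Delta$ at the critical values of $[Q:R]:D\to\P^1$, and meets $\Gamma$ at the images of the $d$ points of $D\cap L$. In the linear system $|\mathcal O_D(d)|$, consider the divisors which are non-reduced or meet $D\cap L$. They form the union of $d$ hyperplanes and of the dual hypersurface of $D$, whose degree is $2g(D)-2+2d^2=3d(d-1)$. This reduced hypersurface of degree $n_d$ does not contain $[Q]$. For general $R$, the line through $[Q]$ and $[R]$ meets it in $n_d$ distinct points. The claim follows.

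On a dense open subset of $\mathcal A$, the points of $E$ are locally given by holomorphic functions. By the claim, each of them is either non-constant or a constant outside $J(p)$. Since $J(p)$ is closed and nowhere dense, $E$ avoids $J(p)$ on a dense subset of $\mathcal A$.
\end{proof}

\section{Proof of Theorem \ref{t:main}}\label{s:proof}

\subsection{Preparatory lemmas}
Fix an admissible map $F$ and write $p:=p_F$. Let $(F_\lambda)_{\lambda\in\Lambda}$ be a neighbourhood of $F=F_0$ in $\Hd$, parametrized by a small ball $\Lambda\subset\C^N$. Set
\[
A_\eta[x_0:x_1:x_2]:=[x_0:x_1:\eta x_2],\qquad f_\lambda:=F_\lambda\circ A_\eta .
\]
The map $f_0$ is conjugate by $A_\eta$ to $[P:Q:\eta R]$, and the maps $f_\lambda$ fill a neighbourhood of $f_0$ in $\Hd$. The set of critical values of $f_\lambda$ is the curve $\Delta_\lambda$ of $F_\lambda$. We write
\[
\ff(\lambda,u):=(\lambda,f_\lambda(u)),\qquad\FF(\lambda,u):=(\lambda,F_\lambda(u)),\qquad\wh\Delta:=\{(\lambda,y):y\in\Delta_\lambda\},
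\]
and $\wh S:=\Lambda\times S$ for any other subset $S$ of $\P^2$. All the fixed sets below are chosen first. Then $\Lambda$ and $\eta\neq0$ are taken small. We may shrink $\Lambda$ to make local bounds uniform. Implicit constants can depend on $\eta$, unless we say otherwise.

\medskip

Let $E^+$ be the closure of $\bigcup_{n\geq0}p^n(E)$. It is a countable compact set containing the attracting cycles of $p$, and $p(E^+)\subset E^+\setminus E$. Take small discs around the attracting cycles, and then smaller discs around the finitely many remaining points of $E^+$. We get an open neighbourhood $V$ of $E^+$ such that $\ov V$ is attracted by the attracting cycles and $p(\ov V)\subset V\setminus E$. Choose open sets $V_2\Subset V_1\Subset V$ containing $E^+\cup p(\ov V)$, and a compact neighbourhood $W$ of $p(\ov V)$ in $V_2\setminus E$. Set
\[
U:=L\setminus\ov V_2,\qquad K:=L\setminus V_1 .
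\]
Thus $K$ is a compact subset of $U$, and $p^{-1}(\ov U\cup E)\subset L\setminus\ov V\subset K$.

After a conjugacy by $\mathrm{GL}_2(\C)$, we can assume that $[0:1:0]\in E^+$. Over $\ov U$ we use the coordinates $(x,z):=(x_1/x_0,x_2/x_0)$, in which $A_\eta(x,z)=(x,\eta z)$. Let $\varrho|dx|$ be the hyperbolic metric of $L\setminus E^+$. The map $p$ is a covering from $L\setminus p^{-1}(E^+)$, which is a proper subset of $L\setminus E^+$, onto $L\setminus E^+$. Hence there is $\kappa<1$ such that
\begin{equation}\label{e:exp}
\varrho(p(x))\,|p'(x)|\geq\kappa^{-2}\varrho(x)\qquad\mbox{ for all }x\in p^{-1}(\ov U).
\end{equation}

Finally, consider the closed tubes
\[
X_r:=\{|x_2|\leq rM(|x_0|^2+|x_1|^2)^{1/2}\},\qquad X_r(S):=X_r\cap\pi^{-1}(S),
\]
where $M$ is so large that $\Gamma\cup\Delta\subset\inte X_1$. The set $O:=\P^2\setminus X_1$ is a ball centred at $o$. As $(\lambda,\eta)\to0$, the maps $f_\lambda$ converge to $F\circ\pi$ uniformly on $X_4$.

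\begin{lemma}\label{l:geom}
For $\Lambda$ and $\eta$ small, the following properties hold for every $\lambda\in\Lambda$.
\begin{enumerate}
\item We have $f_\lambda(X_4)\cup\Delta_\lambda\subset\inte X_1$ and $f_\lambda(X_4(\ov V))\subset X_1(W)$.
\item A point of $f_\lambda(X_4)$ lying over $\ov U\cup W$ has only one preimage in $X_4$, and does not belong to $\Delta_\lambda$.
\item The set $Z_\lambda:=\bigcap_nf_\lambda^n(X_4(\ov V))$ consists of finitely many attracting cycles. They depend holomorphically on $\lambda$, and have the same periods as the attracting cycles of $p$.
\item The map $f_\lambda$ has $d^2$ inverse branches $g_{\lambda,i}:O\to\P^2\setminus X_4$. They are uniform contractions for the Kobayashi metric of $O$, and $\mathcal R_\lambda:=\bigcap_nf_\lambda^{-n}(O)$ is a Cantor set coded by the full shift on $d^2$ symbols.
\end{enumerate}
\end{lemma}

\begin{proof}
Assertion (1) follows from the convergence to $F\circ\pi$. A point of $\Gamma$ over $\ov U\cup W$ is a smooth point of $\Gamma\cup\Delta$. So it is not in $\Delta$, it has one preimage in $L$, and $F$ is invertible near this preimage. As $A_\eta(X_4)$ shrinks to $L$, assertion (2) follows by compactness.

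For (3), choose small discs $D_j$ around the attracting periodic points of $p$, each mapped compactly into the next one along the cycle. A fixed iterate of $f_\lambda$ sends $X_4(\ov V)$ into $\bigcup_jX_4(D_j)$. Moreover, $f_\lambda$ maps each $X_4(\ov D_j)$ into the interior of the next such set. These interiors are biholomorphic to bounded domains, so each return map is a contraction for the Kobayashi metric.

Assertion (4) follows from (1), since $O$ is a ball disjoint from $\Delta_\lambda$ and $\P^2\setminus X_4\Subset O$.
\end{proof}

We now construct the invariant hyperplane field. Write $F_\lambda(x,w)=(G,H)(\lambda,x,w)$ near $p^{-1}(\ov U)\times\{0\}$. To a pair $\Theta=(\alpha,\beta)\in\C\times(\C^N)^*$ we associate the form
\[
\theta:=dz-\alpha\,dx-\beta\,d\lambda .
\]
Let $u\in\wh X_4$ be such that $\ff(u)$ lies over $U$. Then $u$ lies over $L\setminus\ov V$, and $\pi(u)$ is close to $p^{-1}(\ov U)$. A direct computation shows that $D\ff(u)$ sends $\ker\theta$ to $\ker\theta'$, where $\theta'$ is associated with the pair $\ff_*\Theta=(\alpha',\beta')$ given by
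\begin{equation}\label{e:transform}
\begin{aligned}
a&:=G_x+\eta G_w\alpha,&\qquad\alpha'&=(H_x+\eta H_w\alpha)/a,\\
c&:=G_\lambda+\eta G_w\beta,&\beta'&=H_\lambda+\eta H_w\beta-\alpha'c .
\end{aligned}
\end{equation}
Setting $b:=\eta(H_w-\alpha'G_w)$, we have $ab=\eta(G_xH_w-G_wH_x)$ and
\begin{equation}\label{e:forms}
\ff^*\theta'=b\,\theta,\qquad\ff^*dx=a\,dx+c\,d\lambda+\eta G_w\,\theta .
\end{equation}
Suppose that $\Theta$ stays in a fixed bounded set and that $\eta$ is small. Then $|b|$ is comparable to $|\eta|$, and \eqref{e:exp} gives
\begin{equation}\label{e:a}
\varrho(\pi(\ff(u)))\,|a|\geq\kappa^{-1}\varrho(\pi(u)).
\end{equation}

Fix a smooth function $0\leq\psi\leq1$ on $\P^2$, equal to $1$ on $X_3$ and supported in $\inte X_4$.

\begin{lemma}\label{l:theta}
There is a log-Lipschitz map $\Theta=(\alpha,\beta)$ on $\inte\wh X_4(U)$, bounded independently of $\eta$, whose associated form $\theta$ has the following properties.
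\begin{enumerate}
\item Along $\wh\Delta$, the kernel of $\theta$ is the tangent space of $\wh\Delta$.
\item If $u\in\wh X_3$ and $\ff(u)$ lies over $U$, then $D\ff(u)$ maps $\ker\theta_u$ onto $\ker\theta_{\ff(u)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Over a neighbourhood of $\ov U$, the hypersurface $\wh\Delta$ is smooth and transverse to $\partial_z$. So there is a smooth map $\Theta_0$, independent of $\eta$, which satisfies (1). By Lemma \ref{l:geom}(2), the function $\varphi$ equal to $\psi\circ\ff^{-1}$ on $\ff(\wh X_4)$ and to $0$ elsewhere is well defined and smooth over $U$. It vanishes on $\wh\Delta$. Define
\[
\Theta_{n+1}:=(1-\varphi)\Theta_0+\varphi\,\ff_*\Theta_n .
\]
By \eqref{e:transform}, for $\eta$ small, the transformation $\ff_*$ preserves a large ball independent of $\eta$, and is $1/2$-Lipschitz on it. Hence $\Theta_n$ converges to a map $\Theta$ satisfying (1) and (2), and $|\Theta-\Theta_n|\lesssim2^{-n}$. We will show that
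\begin{equation}\label{e:deriv}
\|D\Theta_n\|\lesssim n+1 .
\end{equation}
Locally, this gives $|\Theta(u)-\Theta(u')|\lesssim2^{-n}+(n+1)|u-u'|$ for every $n$. Taking $2^{-n}$ comparable to $|u-u'|$ then proves that $\Theta$ is log-Lipschitz.

Fix a point $u_0$ and $n\geq1$. If $u_0$ has a preimage in $\inte\wh X_3$, then $\Theta_n=\ff_*\Theta_{n-1}$ near $u_0$. Otherwise $\Theta_n=\Theta_1$ near $u_0$, because $\Theta_{n-1}=\Theta_0$ outside $\wh X_1$. Repeating this, we find $j\leq n$ and a backward orbit $u_0,u_1,\dots,u_j$, with $\ff(u_i)=u_{i-1}$, such that $\Theta_{n-i+1}=\ff_*\Theta_{n-i}$ near $u_{i-1}$ for $1\le i\le j$, and $\Theta_{n-j}$ equals $\Theta_0$ or $\Theta_1$ near $u_j$.

At $u_i$, we compute $a,b,c,\theta$ using $\Theta_{n-i}$. Set $B_0:=1$ and $B_i:=|b(u_1)\cdots b(u_i)|$; this sequence is decreasing. Let $\zeta_0$ be a unit tangent vector at $u_0$, and let $\zeta_i$ be its pull-back at $u_i$. By \eqref{e:forms} and \eqref{e:a},
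\[
|\theta(\zeta_i)|\lesssim B_i^{-1},\qquad(\varrho|dx|)(\zeta_i)\leq\kappa\,(\varrho|dx|)(\zeta_{i-1})+O(B_i^{-1}).
\]
As $d\lambda(\zeta_i)$ does not depend on $i$, we obtain $|\zeta_i|\lesssim B_i^{-1}$.

Let $(\dot\alpha_i,\dot\beta_i)$ be the derivative of $\Theta_{n-i}$ along $\zeta_i$. Differentiating \eqref{e:transform} gives
\[
\dot\alpha_{i-1}=\frac ba\,\dot\alpha_i+O(|\zeta_i|),\qquad\dot\beta_{i-1}=b\,\dot\beta_i-\frac{bc}a\,\dot\alpha_i+O(|\zeta_i|),
\]
where the coefficients are evaluated at $u_i$. Set $m_i:=|\dot\beta_i|+M'|\dot\alpha_i|/\varrho(\pi(u_i))$. By \eqref{e:a}, if the constant $M'$ is large enough, then $m_{i-1}\leq|b(u_i)|\,m_i+O(|\zeta_i|)$. Since $m_j\lesssim|\zeta_j|$ and $|b|$ is bounded from below, we get
\[
m_0\lesssim B_j|\zeta_j|+\sum_{i=1}^jB_{i-1}|\zeta_i|\lesssim j+1 .
\]
This is \eqref{e:deriv}.
\end{proof}

From now on, $\partial$ denotes a constant real vector field on $\Lambda$. A \emph{lift} is a vector field on a subset of $\Lambda\times\P^2$ which projects to $\partial$. Convex combinations of lifts are lifts. The next lemma deals with the crossings and the folds.

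\begin{lemma}\label{l:v0}
There are a continuous lift $v_0$ on $\inte\wh X_4$ and a compact set $S\subset X_1(V_2)$ with the following properties.
\begin{enumerate}
\item The field $v_0$ is integrable, and it is log-Lipschitz outside $\wh S$. Its flow preserves $\wh\Delta$.
\item We have $\theta(v_0)=0$ over $K$.
\item Near $\wh X_3(K)$ there is a log-Lipschitz lift $\ff^*v_0$ such that $D\ff\cdot\ff^*v_0=v_0\circ\ff$. It satisfies $\theta(\ff^*v_0)=0$ on $\wh X_3(K)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We construct local solutions and patch them. Over $U$, we take the lift $\partial+\beta(\partial)\partial_z$. It is annihilated by $\theta$. By Lemma \ref{l:theta}, it is tangent to $\wh\Delta$, and its pull-back at any point of $\wh X_3$ is annihilated by $\theta$.

Over $U$, we also define, in the coordinates $(x,w)$ of the source of $F_\lambda$, the form
\[
\vartheta:=dw-\eta\,\big[(\psi\alpha)\circ A_\eta^{-1}\,dx+(\psi\beta)\circ A_\eta^{-1}\,d\lambda\big].
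\]
It is log-Lipschitz, and $A_\eta^*\vartheta=\eta\,\theta$ on $\wh X_3$. It equals $dw$ outside the thin tube $A_\eta(X_4)$, and tends uniformly to $dw$ as $\eta\to0$.

Now take $y\in X_4(\ov V_2)$ and a small ball $B_y$ centred at $y$, lying over $V_1$ and independent of $\eta$. If $u\in X_4(K)$ and $f_\lambda(u)\in B_y$, then $A_\eta(u)$ is close to a point of $K\cap F^{-1}(y)$. We construct a lift $v_y$ on $\wh B_y$ which is tangent to $\wh\Delta$, and whose pull-back by $\FF$ near each point of $K\cap F^{-1}(y)$ is annihilated by $\vartheta$. There are three cases.

\smallskip
\emph{Case 1: $y\notin F(K)$.} We take for $v_y$ the field $\partial$ in the coordinates given by (G1). This case includes the singular points of $\Delta$.

\smallskip
\emph{Case 2: $y\in F(K)$ and $y\notin F(L\cap C)$.} The map $\FF$ is invertible near each point of $K\cap F^{-1}(y)$. Each such point gives a log-Lipschitz form $\FF_*\vartheta$ on $\wh B_y$. If $y\in\Delta$, we add to this list the differential of a holomorphic equation of $\wh\Delta$. By (G2) and (G3), the list has one or two forms. Their restrictions to $T\P^2$ are close to equations of the tangent lines of the branches of $\Gamma\cup\Delta$ at $y$. If there are two forms, these restrictions are therefore independent. If there is only one, we add a constant form independent from it. We let $v_y$ be the unique lift annihilated by both forms. It is log-Lipschitz, by Cramer's rule.

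\smallskip
\emph{Case 3: $y=F(x)$ with $x\in L\cap C$.} By (G1) and (G3), the map $F$ is a fold at $x$. In suitable coordinates near $x$ and $y$, we have $\FF(\lambda,s,r)=(\lambda,s^2,r)$. Let $\sigma$ be the involution $s\mapsto-s$. At $x$, its eigenlines in $T_x\P^2$ are $T_xC$ and $\ker DF(x)$. By (G2) and (G3), the line $T_xL$ is neither of them. So the restrictions of $dw$ and $\sigma^*dw$ to $T\P^2$ are independent near $x$, and the same holds for $\vartheta$ and $\sigma^*\vartheta$.

Let $\tilde v_y$ be the unique lift annihilated by $\vartheta$ and $\sigma^*\vartheta$. It is log-Lipschitz and, by uniqueness, $\sigma$-invariant. Hence it is tangent to $\{s=0\}$, and it descends to a continuous lift $v_y$ tangent to $\wh\Delta$.

The field $v_y$ is integrable. Indeed, away from $\wh\Delta$ its integral curves come from those of $\tilde v_y$, which cannot reach $\{s=0\}$. Thus an integral curve which meets $\wh\Delta$ stays in $\wh\Delta$, where it again comes from an integral curve of $\tilde v_y$.

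Outside $\wh\Delta$, the field $v_y$ is log-Lipschitz. Near a point of $\{s=0\}$ outside the thin tube, $\tilde v_y$ is holomorphic, so $v_y$ is holomorphic near the image of this point. Since $L\cap C$ is finite, $v_y$ is log-Lipschitz outside any prescribed neighbourhood of $\Lambda\times\{y\}$, provided that $\Lambda$ and $\eta$ are small.

\smallskip
Cover $X_4$ by $\pi^{-1}(U)$ and finitely many balls $B_y$, in such a way that each singular point $y$ of $\Gamma\cup\Delta$ belongs only to its own ball. Let $v_0$ be the combination of the local fields given by a subordinate partition of unity, independent of $\eta$. Then $v_0=v_y$ on a fixed neighbourhood of each singular point $y$. Let $S$ be a union of small closed balls centred at the points of $F(L\cap C)$ and contained in these neighbourhoods.

The field $v_0$ is log-Lipschitz outside $\wh S$, and is given by Case 3 near $\wh S$. It is tangent to $\wh\Delta$ at smooth points, and is given by Case 1 near the singular points of $\Delta$. This proves (1). Property (2) holds because the balls $B_y$ lie over $V_1$. The critical points of $\ff$ in $\wh X_4$ are mapped into $\wh S$. Near $\ff^{-1}(\wh S)$ we define $\ff^*v_0:=A_\eta^*\tilde v_y$, and elsewhere we use the ordinary pull-back. The equation in (3) holds for each local field, hence for $v_0$.
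\end{proof}

\subsection{The invariant vector field}

\begin{proposition}\label{p:field}
There is a continuous lift $v$ on $\wh X_3$ such that $D\ff\cdot v=v\circ\ff$. It is integrable in the interior of $\wh X_3$, and its flow preserves $\wh\Delta$.
\end{proposition}

\begin{proof}
\emph{Step 1: the region over $V$.} Set $Y:=\inte\wh X_4(V)$ and $Z:=\{(\lambda,u):u\in Z_\lambda\}$. By Lemma \ref{l:geom}, the map $\ff$ embeds $Y$ into $\wh X_1(W)\setminus\wh\Delta$, and $\bigcap_n\ff^n(Y)=Z$. Choose a smooth function $0\leq\chi\leq1$ on $\P^2$, supported in $\inte X_4(V)$ and equal to $1$ near $X_3(\ov V_1)$. Define a lift $v_1$ on $Y\setminus Z$ by setting $v_1:=v_0$ outside $\ff(Y)$ and
\begin{equation}\label{e:v1}
v_1(\ff(u)):=(1-\chi(u))\,v_0(\ff(u))+\chi(u)\,D\ff(u)\,v_1(u)\qquad\mbox{ for }u\in Y\setminus Z .
\end{equation}
This recursive definition is locally finite. The field $v_1$ is invariant near $\wh X_3(\ov V_1)$.

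The field $v_0$ is log-Lipschitz on $\ff(Y)$: we can assume that $S$, which is a small neighbourhood of finitely many points over $E$, does not meet $X_1(W)$. Wherever $\chi$ is not locally equal to $1$, the field $v_1$ coincides with $v_0$ and is log-Lipschitz. It follows that, locally, $v_1$ is either log-Lipschitz or the image of $v_0$ by a biholomorphism. So it is integrable on $Y\setminus Z$.

Near $Z$, use coordinates centred at the points of $Z_\lambda$ and depending holomorphically on $\lambda$. Choose norms in which $\|Df_\lambda\|\leq\kappa'<1$ on small balls. Write $v_1=\partial+\nu$. Invariance gives $|\nu(\ff(u))|\leq\kappa'|\nu(u)|+O(|u|)$. If $u\notin Z$ needs $n$ backward steps to leave these balls, then $|\nu(u)|\lesssim(n+1)\kappa'^{\,n}$. So $v_1$ extends continuously to $Z$, with $\nu=0$ there.

Let $\gamma$ be an integral curve with $\gamma(0)\in Z$, defined for $|t|\leq\tau$. The local inverse of $\ff$ preserves $v_1$, and $v_1$ is bounded near $Z$. If $\tau$ is small, then by induction all the curves $\ff^{-n}\circ\gamma$ are defined and stay within distance $O(\tau)$ of $Z$. As $\ff^{-1}$ expands the distance to $Z$, the curve $\gamma$ lies in $Z$. Thus $v_1$ is integrable on $Y$.

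\medskip
\emph{Step 2: the basins.} Let $\mathcal B$ be the set of points of $\wh X_3$ whose orbit enters $\wh X_3(V_1)$. It is relatively open and contains $\wh X_3(\ov V)$. We set $v:=v_1$ over $V_1$, and extend $v$ to $\mathcal B$ by pulling it back, as follows.

Suppose that $u\in\wh X_3(K)$ and that $\ff(u)$ lies over $V_1$. If $\ff(u)\in\ff(Y)$, then $u\in Y$ by Lemma \ref{l:geom}(2), and $v_1=v_0$ near $u$. In all cases, \eqref{e:v1} shows that near $u$ the field $v_1$ has the pull-back
\begin{equation}\label{e:exit}
v=(1-\chi)\,\ff^*v_0+\chi\,v_0 .
\end{equation}
By Lemma \ref{l:v0}, this field is log-Lipschitz, is annihilated by $\theta$ at $u$, and is bounded uniformly on the set of such points $u$. At all the remaining points of $\mathcal B$, both $u$ and $\ff(u)$ lie over $K$. There $\ff$ is locally invertible and preserves $\ker\theta$, so we can continue to pull back.

These definitions fit together, because $v_1$ is invariant near $\wh X_3(\ov V_1)$. We obtain an invariant lift $v$ on $\mathcal B$. At the points over $K$, it is log-Lipschitz and satisfies $\theta(v)=0$.

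\medskip
\emph{Step 3: extension to $\mathcal J:=\wh X_3\setminus\mathcal B$.} Over $K$, a lift annihilated by $\theta$ has the form
\[
v=\partial+\xi\,\partial_x+(\alpha\xi+\beta(\partial))\,\partial_z .
\]
When $u$ and $\ff(u)$ lie over $K$, invariance at $u$ is equivalent, by \eqref{e:forms}, to
\[
\xi(\ff(u))=a(u)\xi(u)+c_\partial(u),
\]
where $a$ and $c_\partial:=c(\partial)$ are computed from $\Theta(u)$. These two functions are bounded and log-Lipschitz. Write $u_i:=\ff^i(u)$ and $a_n(u):=a(u_0)\cdots a(u_{n-1})$. If $u\in\mathcal B$ and $u_0,\dots,u_n$ lie over $K$, then
\begin{equation}\label{e:series}
\xi(u)=-\sum_{i=0}^{n-1}\frac{c_\partial(u_i)}{a_{i+1}(u)}+\frac{\xi(u_n)}{a_n(u)},\qquad|a_n(u)|\gtrsim\kappa^{-n},
\end{equation}
where the inequality comes from \eqref{e:a}. Taking $n$ maximal and using \eqref{e:exit}, we see that $\xi$ is bounded on the part of $\mathcal B$ over $K$.

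The orbit of a point of $\mathcal J$ stays over $L\setminus\ov V$, which lies in the interior of $K$. On $\mathcal J$, we define $\xi$ by the infinite series corresponding to \eqref{e:series}. For each $n$, formula \eqref{e:series} then holds in a neighbourhood of $\mathcal J$, with a last term $O(\kappa^n)$. Hence $v$ is continuous and invariant on all of $\wh X_3$.

\medskip
\emph{Step 4: uniqueness of integral curves.} It remains to consider two integral curves $\gamma,\gamma'$ with $\gamma(0)=\gamma'(0)\in\mathcal J$. All the curves $\ff^n\circ\gamma$ and $\ff^n\circ\gamma'$ are integral curves of the bounded field $v$, and they start over $L\setminus\ov V$. For $|t|\leq\tau$, with $\tau$ small and independent of $n$, they stay over $K$ and within distance $O(\tau)$ of each other. In particular, $\gamma(t)$ and $\gamma'(t)$ belong to $\mathcal J$.

Fix such a $t$. The two points have the same parameter. Write $(x_n,z_n)$ and $(x'_n,z'_n)$ for their orbits, and set
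\[
d_n:=\varrho(x_n)|x_n-x_n'|,\qquad e_n:=|z_n-z_n'| .
\]
By \eqref{e:exp} and the formula $f_\lambda(x,z)=F_\lambda(x,\eta z)$, there is a constant $M_0$, independent of $\eta$, such that
\[
d_n\leq\kappa\,d_{n+1}+M_0|\eta|e_n,\qquad e_{n+1}\leq M_0(d_n+|\eta|e_n).
\]
The first inequality gives $\sup d_n\leq M_0(1-\kappa)^{-1}|\eta|\sup e_n$. For $\eta$ small, the second one then gives $e_{n+1}\leq\frac12\sup_m e_m$, so $\sup e_n=e_0$. Therefore the distance between the two orbits is at all times $O(|\gamma(t)-\gamma'(t)|)$.

We now compare the two series defining $\xi$. Their $i$-th terms differ by at most a constant times $(i+1)\kappa^i\,\ell(|\gamma(t)-\gamma'(t)|)$. Since $\alpha$ and $\beta$ are log-Lipschitz, we get
\[
|v(\gamma(t))-v(\gamma'(t))|\lesssim\ell(|\gamma(t)-\gamma'(t)|).
\]
Osgood's argument yields $\gamma=\gamma'$ near $t=0$. So $v$ is integrable.

\medskip
Finally, over $K$ the field $v$ is tangent to the smooth hypersurface $\wh\Delta$, by Lemma \ref{l:theta}(1). Near the points of $\wh\Delta$ over $V_1$, it equals $v_0$. Hence its flow preserves $\wh\Delta$.
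\end{proof}

\subsection{Proof of Theorem \ref{t:main}}
By Lemma \ref{l:dense}, it is enough to prove the following more precise statement.

\begin{theorem}\label{t:precise}
Let $F$ be admissible and let $\eta\neq0$ be small enough. For $\lambda$ close to $0$, there is a continuous family of homeomorphisms $h_\lambda$ of $\P^2$ such that $h_0=\mathrm{id}$ and $h_\lambda\circ f_0=f_\lambda\circ h_\lambda$.
\end{theorem}

\begin{proof}
Let $(t_1,\dots,t_{2N})$ be real linear coordinates on $\Lambda$. Apply Proposition \ref{p:field} to each field $\partial/\partial t_j$. The resulting local flows commute with $\ff$, because $\ff$ maps integral curves to integral curves. Compose them in a fixed order, for the times $t_1,\dots,t_{2N}$, starting from $\{0\}\times X_2$.

For $\lambda$ small, we obtain a continuous family of open embeddings $h_\lambda$ of $\Omega:=\inte X_2$ into $X_3$. It satisfies the hypotheses of Lemma \ref{l:lift}. Since the inverse flows are close to the identity, we also have $h_\lambda(\Omega)\supset X_1$. Applying Lemma \ref{l:lift} repeatedly, we extend $h_\lambda$ to a continuous family of conjugacies
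\[
\P^2\setminus\mathcal R_0=\bigcup_nf_0^{-n}(\Omega)\ \longrightarrow\ \bigcup_nf_\lambda^{-n}(h_\lambda(\Omega))=\P^2\setminus\mathcal R_\lambda .
\]

Set $O':=\P^2\setminus\Omega$. This is a neighbourhood of $\mathcal R_0$, and it contains all the sets $g_{0,i}(O)$. As $h_\lambda$ is injective and $h_\lambda(\Omega)\supset X_1$, we have $h_\lambda(O'\setminus\mathcal R_0)\subset O$. By continuity in $\lambda$, we have $h_\lambda\circ g_{0,i}=g_{\lambda,i}\circ h_\lambda$ on $O'\setminus\mathcal R_0$. Therefore
\[
h_\lambda\big(g_{0,i_1}\circ\dots\circ g_{0,i_n}(O')\setminus\mathcal R_0\big)\subset g_{\lambda,i_1}\circ\dots\circ g_{\lambda,i_n}(O).
\]
The diameters of the sets on the right tend to $0$ uniformly as $n\to\infty$. Send each point of $\mathcal R_0$ to the point of $\mathcal R_\lambda$ with the same code. This extends $h_\lambda$ to a bijection of $\P^2$ which is continuous in $(\lambda,u)$. Thus $h_\lambda$ is a homeomorphism, and it conjugates $f_0$ to $f_\lambda$.
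\end{proof}

\section{Further results and remarks}\label{s:further}

\subsection{Conjugacy classes}
The dynamics of the maps in Theorem \ref{t:precise} retains information about the rational map $p$.

\begin{proposition}\label{p:dyn}
The Julia set of $f_0$ is the Cantor set $\mathcal R_0$. The attracting cycles of $f_0$ are in bijection with those of $p$, and have the same periods.
\end{proposition}

\begin{proof}
For $y\in O$, the preimages $f_0^{-n}(y)$ are equally distributed among the cylinders of length $n$ of Lemma \ref{l:geom}(4). For generic $y$, they equidistribute to the measure of maximal entropy \cite{DS10}. So the support of this measure is $\mathcal R_0$.

The cycles in $\mathcal R_0$ are repelling. Any other cycle lies in $X_1$, and either is contained in $Z_0$ or stays over $K$. In the latter case, the line field $\ker\theta\cap T\P^2$ is invariant along the cycle. By \eqref{e:forms} and \eqref{e:a}, the corresponding eigenvalue has modulus larger than $1$. We conclude with Lemma \ref{l:geom}(3).
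\end{proof}

\begin{proof}[Proof of Corollary \ref{c:infinite}]
For every $m\geq1$ there is a hyperbolic polynomial $x^d+c$ with an attracting cycle of period $m$, and this cycle persists under perturbation. Every rational map of degree $d$ is of the form $p_F$. By Lemma \ref{l:dense}, Theorem \ref{t:precise}, and Proposition \ref{p:dyn}, there is a structurally stable map in $\Hd$ with finitely many attracting cycles, one of which has period $m$. The set of periods of the attracting cycles is a topological invariant, so there are infinitely many conjugacy classes.
\end{proof}

\subsection{Measures outside the Julia set}
The restriction $f_0:f_0^{-1}(O)\to O$ is a polynomial-like map of topological degree $d^2$, and it carries the Julia set. The tube $X_1$ is a trapping region around the line $L$, with star-shaped sections. By Dinh's theorem on such regions \cite{Dinh07}, the attracting set $\bigcap_nf_0^n(X_1)$ supports a mixing measure of entropy exactly $\log d$. This measure lies outside $J$, at the threshold of \cite{dTh06,Dinh07}. Theorem \ref{t:precise} shows that it persists in the whole family, together with every other invariant measure, through a single family of homeomorphisms of $\P^2$.

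\subsection{Higher dimensions}
We used in an essential way that $\Gamma\cup\Delta$ has finitely many singular points, which can all be placed over the Fatou set of $p$. In $\P^k$ with $k\geq3$, the analogous singular locus has positive dimension, and this is no longer possible. We do not know whether structurally stable endomorphisms of $\P^k$ exist for $k\geq3$.

\end{document}
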